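\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\End}{{\rm End}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\Fil}{{\rm Fil}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
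\newtheorem{cor}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Tate Cycles on Abelian Varieties and Crystalline Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an Abelian variety over a sufficiently large number field. We prove that the Mumford--Tate conjecture holds for $A$ as soon as there is one prime of good reduction at which the Hodge filtration is in general position with respect to the crystalline Frobenius. A counterexample would therefore force an unexpected algebraic relation among crystalline periods at a set of primes of density $1$. In particular, the $p$-adic analogue of Grothendieck's period conjecture implies the Mumford--Tate conjecture for all Abelian varieties.
\end{abstract}

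\maketitle

\section{Introduction and Statement of Results}\label{intro}

Fix a number field $K\subset\Qbar\subset\C$ and an Abelian variety $A$ over $K$ of dimension $g$. Put
\[
V=H^1(A(\C),\Q).
\]
For each prime $\ell$ the group $\Gal(\Qbar/K)$ acts on $V\otimes\Q_\ell$, and we write $G_\ell$ for the Zariski closure of its image. Throughout, $K$ is taken so large that every $G_\ell$ is connected; a finite extension achieves this \cite{Serre-Ribet}. The Tate cycles on the powers of $A$ are the invariants of $G_\ell$, and the Hodge cycles are the invariants of the Mumford--Tate group $G\subset\GL(V)$. By a theorem of Deligne \cite{Deligne-Hodge}, $G_\ell\subset G\otimes\Q_\ell$.

\begin{conjecture}[Mumford--Tate]\label{MT}
For every $\ell$ we have $G_\ell=G\otimes\Q_\ell$. Equivalently, the Tate cycles on all powers of $A$ are spanned by Hodge cycles.
\end{conjecture}

For the powers of $A$, the Tate conjecture amounts to the Hodge conjecture together with this statement. Conjecture \ref{MT} holds if $A$ has complex multiplication \cite{Pohlmann}, and under various numerical hypotheses, for which see Pink \cite{Pink} and Vasiu \cite{Vasiu}. It is stable under products \cite{Commelin}. To our knowledge, the literature does not settle it even for fourfolds with endomorphism ring $\Z$.

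\medskip
Murty and Patankar \cite{MP} showed that, in the presence of complex multiplication, finitely many primes suffice to recognise a Tate cycle. Here $A$ is arbitrary, and we ask what one prime says about the Tate cycles when the Hodge filtration is used along with the Frobenius.

The de Rham components of the Hodge cycles are defined over $K$, and they cut out a form $G_\dR\subset\GL(H^1_\dR(A/K))$ of $G$. The stabiliser of the Hodge filtration $\Fil^1$ is a parabolic subgroup $P$ of $G_\dR$. At a prime $v$ of good reduction, the Frobenius endomorphism of the reduction acts on crystalline cohomology. By \cite{BO} and \cite{Blasius}, this gives a semisimple element
\[
\varphi_v\in G_\dR(K_v).
\]
We call its matrix entries in a basis of $H^1_\dR(A/K)$ the \emph{crystalline periods} at $v$, and we write $K(\varphi_v)$ for the field that they generate.

\begin{defn}
The prime $v$ is \emph{non-critical} for $A$ if every Borel subgroup $B$ of $G_\dR\otimes\overline{K}_v$ containing $\varphi_v$ is transverse to $P$, that is,
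\[
\Lie B+\Lie P=\Lie G_\dR .
\]
\end{defn}

If $G=\GSp_{2g}$, this says that $\Fil^1$ is transverse to every $\varphi_v$-stable Lagrangian subspace. If moreover $\varphi_v$ has distinct eigenvalues, it is the non-vanishing of $2^g$ determinants. If $A$ has complex multiplication, the condition is empty.

\begin{theorem}\label{oneprime}
If some prime of good reduction is non-critical for $A$, then the Mumford--Tate conjecture holds for $A$.
\end{theorem}

\begin{remark}
The terminology is borrowed from the theory of refinements of crystalline representations \cite{BC}. For an elliptic curve without complex multiplication and an ordinary prime, it means that the local Galois representation does not split. Whether non-critical primes exist is thus a higher rank form of Greenberg's question on local indecomposability \cite{GV}.
\end{remark}

\begin{remark}
There is a classical criterion at one prime, going back to Serre \cite{Serre-Ribet}: it suffices that the Frobenius torus have the same rank as $G$. For all primes outside a set of density $0$, that hypothesis is equivalent to the conjecture. Theorem \ref{oneprime} makes no assumption on the rank of the Frobenius torus, and its hypothesis follows from a conjecture of a different nature.
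\end{remark}

The conjugacy class of $\varphi_v$ is defined over $\Qbar$, because the eigenvalues of $\varphi_v$ are algebraic. One expects that the crystalline periods satisfy no further relations. We use the following form of the $p$-adic analogue of Grothendieck's period conjecture. Such analogues originate with Andr\'e \cite{Andre} and have been developed by Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF}.

\begin{conjecture}\label{periods}
If $\varphi_v$ is a regular element of $G_\dR$, then
\[
\trdeg_K K(\varphi_v)=\dim G-\rank G .
\]
\end{conjecture}

\begin{theorem}\label{implication}
The primes $v$ at which $\varphi_v$ is regular have density $1$. If the Mumford--Tate conjecture fails for $A$, then at every one of these primes
\[
\trdeg_K K(\varphi_v)<\dim G-\rank G .
\]
Hence Conjecture \ref{periods}, for $A$ and a single such prime, implies Conjecture \ref{MT} for $A$ and all $\ell$.
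\end{theorem}

Thus a local statement about transcendence determines the global Galois image up to finite index in its Zariski closure. There is also a consequence for Tate's conjecture that Tate cycles are spanned by \emph{almost algebraic} ones, those whose reductions are algebraic at all but finitely many primes (see \cite{Tate} and the introduction of \cite{MP}).

\begin{cor}\label{almost}
Suppose that $A$ has a non-critical prime, or that Conjecture \ref{periods} holds for $A$ at one prime where $\varphi_v$ is regular. Then the Tate cycles on all powers of $A$ are spanned by almost algebraic cycles. On each power of $A$, the Hodge conjecture implies the Tate conjecture.
\end{cor}

Indeed, Hodge cycles specialise to algebraic cycles at primes of good reduction, by the recent preprints \cite{OpenAI} (see Milne's account \cite{Milne}). These preprints are used nowhere else.

\medskip
For an ordinary prime and trivial endomorphism ring, one determinant is enough. Choose a polarisation, and suppose that $v$ is ordinary and that $\varphi_v$ has $2g$ distinct eigenvalues. Take a symplectic basis $e_1,\dots,e_g,f_1,\dots,f_g$ of eigenvectors, in which the $f_j$ span the unit root subspace. This subspace is complementary to $\Fil^1$. So there is a unique matrix $(q_{ij})$ over $\overline{K}_v$ such that $\Fil^1$ is spanned by the vectors
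\begin{equation}\label{ST}
e_i+\sum_j q_{ij}f_j ,\qquad 1\le i\le g.
\end{equation}
Up to normalisation, the $q_{ij}$ are the logarithmic Serre--Tate coordinates of $A$.

\begin{theorem}\label{ordinary}
In this situation, assume that $\End(A_{\Qbar})=\Z$. If $q_{ii}\neq0$ for at least one $i$, then $G_\ell=\GSp_{2g}$ for all $\ell$.
\end{theorem}

This has an unconditional consequence for families, in which the degree of the points is not bounded.

\begin{cor}\label{family}
Let $\mathcal A\to\mathcal U$ be a polarised Abelian scheme of relative dimension $g$ over a smooth curve over $\mathcal O_K[1/N]$. Assume that $\mathcal U_\C$ is connected and that the monodromy is Zariski dense in $\Sp_{2g}$. Let $u$ be a closed point of $\mathcal U$ such that $\mathcal A_u$ is ordinary and every power of its Frobenius has distinct eigenvalues. Then each closed disc in the residue disc of $u$ contains only finitely many algebraic points $x$ for which the $\ell$-adic monodromy groups of $\mathcal A_x$ are smaller than $\GSp_{2g}$.
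\end{cor}

\begin{remark}
We fall short of a proof of Conjecture \ref{MT}. We cannot show that a non-critical prime always exists, even assuming the Mumford--Tate conjecture, and Conjecture \ref{periods} is far beyond present methods.
\end{remark}

\begin{remark}
The use of Hodge--Tate cocharacters and minuscule weights to study $G_\ell$ is due to Serre \cite{Serre-HT} and Pink \cite{Pink}. Noot \cite{Noot} related $G_\ell$ to Serre--Tate theory. Section \ref{auxiliary} rests on a construction of Deligne \cite{Deligne-Shimura}, and the idea of applying Faltings' theorem to the resulting varieties is found in Vasiu \cite{Vasiu} and Commelin \cite{Commelin}. That a global restriction on the Galois representation confines the Hodge filtration, relative to the centraliser of Frobenius, is the guiding idea of Lawrence and Venkatesh \cite{LV}. The step that we add is the Main Lemma, which turns general position into a statement about roots.
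\end{remark}

Section \ref{background} collects the results that we quote. Section \ref{auxiliary} extends Faltings' theorem to certain representations of the derived group of $G$. The Main Lemma occupies Section \ref{main}, and the last three sections prove the three theorems in turn.

\section{Background on monodromy groups}\label{background}

The following four results hold for every Abelian variety over a sufficiently large number field.

\begin{enumerate}[(A)]
\item (Faltings \cite{Faltings}.) The group $G_\ell$ is reductive and has the same commutant in $\End(V\otimes\Q_\ell)$ as $G$. Hence the irreducible $G$-submodules of $V\otimes\Qbar_\ell$ remain irreducible under $G_\ell$, and non-isomorphic ones remain non-isomorphic. Also, the centre of $G_\ell$ is central in $G$.
\item (Serre \cite{Serre-Ribet}; see also \cite{LP}.) The rank of $G_\ell$ is independent of $\ell$. For a set of primes $w$ of density $1$, the Frobenius at $w$ generates a Zariski dense subgroup of a maximal torus of $G_\ell$.
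\item (Pink \cite[Corollary 5.11]{Pink}.) The irreducible $G_\ell$-submodules of $V\otimes\Qbar_\ell$ are minuscule. That is, the weights of each have multiplicity one and form one orbit of the Weyl group.
\item (Kisin and Zhou \cite{KZ}.) If $w\nmid2\ell$ is a prime of good reduction, the geometric conjugacy class in $G$ of the Frobenius at $w$ is defined over $\Q$.
\end{enumerate}

\begin{lem}\label{rank}
If $\rank G_p=\rank G$ for one prime $p$, then $G_\ell=G\otimes\Q_\ell$ for all $\ell$.
\end{lem}

\begin{proof}
By (B), every $G_\ell$ has maximal rank. By Borel and de Siebenthal \cite{BdS}, it is therefore the connected centraliser in $G$ of its own centre. That centre is central in $G$, by (A).
\end{proof}

Now fix a prime $v$ of good reduction, of residue characteristic $p$, and an embedding $\iota:\Qbar\to\Qpbar$ inducing $v$. Put
\[
H=G_p\otimes\Qpbar .
\]
Let $\mu_\infty$ be the Hodge cocharacter of $G$, with weight $1$ on $V^{1,0}$ and $0$ on $V^{0,1}$. Its conjugacy class $[\mu_\infty]$ is defined over $\Qbar$. By definition of $G$, no proper subgroup defined over $\Q$ contains its image.

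\begin{lem}\label{transport}
\begin{enumerate}[(a)]
\item For every $\sigma\in\Gal(\Qbar/\Q)$, the class $\iota\sigma[\mu_\infty]$ contains a cocharacter $\mu_\sigma$ of $H$.
\item There is an identification of $H^1_\dR(A/K)\otimes_\iota\Qpbar$ with $V\otimes\Qpbar$ which carries $G_\dR$ to $G$ and $\varphi_v$ to an element of $H$. Under it, $\Fil^1$ is the weight one space of a cocharacter $\mu$ of $H$ in the class $\iota[\mu_\infty]$.
\end{enumerate}
\end{lem}

\begin{proof}
Restrict the representations of $G_p$ to the decomposition group defined by $\iota\sigma$. They are de Rham, so Fontaine's functor $D_\dR$, with scalars extended to $\Qpbar$, is a fibre functor with an exact tensor filtration. Over an algebraically closed field it is isomorphic to the forgetful functor. The filtration is then split by a cocharacter $\mu_\sigma$ of $H$ \cite[IV.2.4]{Saavedra}.

By the theorem of Blasius and Wintenberger \cite{Blasius}, $D_\dR$ takes the $p$-adic component of a Hodge cycle to its de Rham component. The resulting isomorphism
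\[
V\otimes\Qpbar\simeq H^1_\dR(A/K)\otimes_{\iota\sigma}\Qpbar
\]
therefore respects all Hodge cycles. Such isomorphisms form a $G$-torsor defined over $K$, and one of its complex points is the comparison with Betti cohomology. This shows that $\mu_\sigma\in\iota\sigma[\mu_\infty]$.

For $\sigma=1$ the representations are crystalline. The linearised Frobenius is a tensor automorphism of the fibre functor, and so it is an element of $H$.
\end{proof}

We also need two classical facts about a simple Lie algebra $\fs$ over an algebraically closed field of characteristic $0$, and a semisimple element $x\in\fs$.

\begin{enumerate}[(A)]\setcounter{enumi}{4}
\item (\cite[1.3]{Deligne-Shimura}, \cite{Serre-HT}.) Suppose that $x$ has exactly two eigenvalues on an irreducible representation $W$. Then, up to isomorphism, one of the following holds:
\begin{enumerate}[(i)]
\item $\fs$ is $\fsl(W)$, $\fsp(W)$ or $\fso(W)$;
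\item $\fs=\fsl(U)$, $W=\wedge^kU$, and $x$ has two eigenvalues on $U$, one of multiplicity one;
\item $\fs=\fso(U)$, $W$ is a spin or half-spin representation, and $x$ has rank two on $U$.
\end{enumerate}
\item (Kostant; see \cite[Theorems 1.1 and 1.2]{Katz}.) Suppose that $\fs\subset\fsl(U)$ is irreducible. If $x$ has two eigenvalues on $U$, one of multiplicity one, then $\fs=\fsl(U)$. If $x$ has rank two on $U$, then $\fs$ is $\fsl(U)$, $\fsp(U)$ or $\fso(U)$.
\end{enumerate}

\section{Auxiliary Abelian varieties and Faltings' theorem}\label{auxiliary}

Let $\fg$ and $\fh$ be the derived Lie algebras of $G$ and $H$. We use $\iota$ to identify representations of $\fg$ over $\Qbar$ with representations over $\Qpbar$. As $\fg$ is defined over $\Q$, a representation $W$ has Galois conjugates $\sigma W$.

For a cocharacter $\nu$ of $G$, let $x(\nu)$ be the projection of its derivative to $\fg$. If $\nu$ takes values in $H$, then $x(\nu)\in\fh$, because the centre of $H$ is central in $G$.

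\begin{defn}
A non-trivial irreducible representation $W$ of $\fg$ over $\Qbar$ is \emph{admissible} if, on every $\sigma W$, the element $x(\mu_\infty)$ either vanishes or has exactly two eigenvalues, which differ by $1$.
\end{defn}

Each irreducible constituent of $V\otimes\Qbar$ is a tensor product of representations of the simple factors of $\fg$. Its non-trivial tensor factors are admissible, since $\mu_\infty$ has only the weights $0$ and $1$ on $V$.

\begin{prop}\label{Faltingsplus}
Let $W$ be admissible.
\begin{enumerate}[(a)]
\item The restriction of $W$ to $\fh$ is irreducible.
\item If $W'$ is an irreducible representation of $\fg$ and $W'|_\fh\simeq W|_\fh$, then $W'\simeq W$.
\end{enumerate}
\end{prop}

\begin{proof}
We first attach an Abelian variety to $W$, following \cite[2.3]{Deligne-Shimura}. The real Lie algebra $\fg_{\mathbb R}$ is an inner form of its compact form. So complex conjugation takes each irreducible representation to its dual, an operation which commutes with the Galois action. We can therefore choose a Galois CM field $E\subset\Qbar$ such that $\Gal(\Qbar/E)$ fixes every isomorphism class of irreducible representations. Fix a CM type $\Phi$ of $E$.

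A multiple of $W$ descends to $E$. Thus there is an $E$-vector space $M$, with an $E$-linear action of $\fg$, such that
\[
M_\sigma:=M\otimes_{E,\sigma}\C\simeq(\sigma W)_\C^{\oplus n}
\]
for each embedding $\sigma$ of $E$. We define a subspace $M_\sigma^{1,0}$ as follows. If $x(\mu_\infty)$ has two eigenvalues on $M_\sigma$, it is the eigenspace for the larger one. If $x(\mu_\infty)$ vanishes on $M_\sigma$, it is $M_\sigma$ for $\sigma\in\Phi$ and $0$ for $\sigma\notin\Phi$.

Complex conjugation exchanges $M_\sigma$ with $M_{\bar\sigma}$ and changes the sign of $x(\mu_\infty)$. So we obtain a rational Hodge structure of type $\{(1,0),(0,1)\}$ on $M$. Its grading operator on $M_\sigma$ is $x(\mu_\infty)+z_\sigma$, for rational numbers $z_\sigma$ with $z_\sigma+z_{\bar\sigma}=1$. The Hodge structure therefore factors through the group $G_M$ generated by the image of the simply connected group of $\fg$ and the torus
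\[
R=\{e\in{\rm Res}_{E/\Q}\mathbb G_m:\ e\bar e\in\mathbb G_m\}.
\]
The Weil operator induces the same involution on the image of $\fg$ as that of $V$ does, and $R/\mathbb G_m$ is compact over $\mathbb R$. It thus induces a Cartan involution of $G_M/\mathbb G_m$, and $M$ is polarisable \cite[1.1]{Deligne-Shimura}. Hence $M=H^1(B(\C),\Q)$ for a complex Abelian variety $B$.

The Shimura varieties of $G$ and $G_M$ both map to that of $G_M^{\rm ad}$, and the points defined by $A$ and $B$ have the same image. These maps are defined over $\Qbar$, and the second is finite. So $B$ is defined over a number field.

Now let $W'$ be as in (b); for (a), take $W'=W$. By Lemma \ref{transport}(a), the elements $x(\mu_\sigma)$ lie in $\fh$. It follows that for every $\sigma$ the eigenvalues of $x(\mu_\infty)$ on $\sigma W$ and $\sigma W'$ agree, with multiplicities. So $W'$ is admissible. Construct $M'$ and $B'$ from it, using the same $E$ and $\Phi$. Then
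\begin{equation}\label{slopes}
\frac{\dim M_\sigma^{1,0}}{\dim M_\sigma}=\frac{\dim (M'_\sigma)^{1,0}}{\dim M'_\sigma}\qquad\text{for all }\sigma .
\end{equation}

Let $\widetilde G$ be the Mumford--Tate group of $A\times B\times B'$, and let $\widetilde H$ be its connected $p$-adic monodromy group over $\Qpbar$. By construction, $\Lie\widetilde G$ lies in the sum of the diagonal copy of $\fg$ and an abelian Lie algebra commuting with it. As $\widetilde G\to G$ and $\widetilde H\to H$ are surjective, the derived Lie algebras of $\widetilde G$ and $\widetilde H$ are $\fg$ and $\fh$. The spaces $M\otimes_E\Qbar$ and $M'\otimes_E\Qbar$ are multiples of irreducible representations $\widetilde W$ and $\widetilde W'$ of $\widetilde G$, which extend $W$ and $W'$. By (A) for $A\times B\times B'$, the group $\widetilde H$ is irreducible on $\widetilde W$. This proves (a).

For (b), the space ${\rm Hom}_\fh(\widetilde W,\widetilde W')$ is a line, on which $\widetilde H$ acts by a character $\chi$. The power $\chi^{\dim W}$ is the restriction of the character
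\[
\psi=\det\widetilde W'\otimes(\det\widetilde W)^{-1}
\]
of $\widetilde G$. By \eqref{slopes}, every Galois conjugate of $\psi$ is trivial on the Hodge cocharacter. The common kernel of these conjugates is defined over $\Q$, so it is all of $\widetilde G$. Thus $\psi=1$, and $\chi=1$ because $\widetilde H$ is connected. So $\widetilde W$ and $\widetilde W'$ are isomorphic under $\widetilde H$, and by (A) they are isomorphic under $\widetilde G$.
\end{proof}

\section{Proof of the Main Lemma}\label{main}

In this section $H\subset G$ may be any connected reductive groups over an algebraically closed field of characteristic $0$. For a cocharacter $\nu$, we write $P_G(\nu)$ for the parabolic subgroup whose Lie algebra is the sum of the non-negative weight spaces of $\nu$.

\begin{lem}[Main Lemma]\label{mainlemma}
Assume that the centre of $H$ is central in $G$. Let $\mu$ be a cocharacter of $H$ whose weights on $\Lie G$ lie in $\{-1,0,1\}$. Let $T$ be a maximal torus of $H$ such that every Borel subgroup of $G$ containing $T$ is transverse to $P_G(\mu)$. Let $\mu_0$ be a cocharacter of $T$ conjugate to $\mu$ under $H$. Then every weight $\beta$ of $T$ on $\Lie G$ with $\langle\beta,\mu_0\rangle\ne0$ is a root of $H$.
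\end{lem}

\begin{proof}
Replacing $\beta$ by $-\beta$ if necessary, we may assume that $\langle\beta,\mu_0\rangle=-1$. Let $\Psi$ be the set of roots $\alpha$ of $H$ with $\langle\alpha,\mu_0\rangle=-1$. Consider a cocharacter $\nu$ of $T$ which is regular for $H$ and satisfies
\begin{equation}\label{cone}
\langle\alpha,\nu\rangle>0\qquad\text{for all }\alpha\in\Psi .
\end{equation}
Then $P_H(\nu)$ is a Borel subgroup of $H$, for which $\mu_0$ is antidominant.

By the Bruhat decomposition of $H$, there are $b\in P_H(\nu)$ and an element $w$ of the Weyl group of $H$ such that
\[
P_G(\mu)=b\,P_G(w\mu_0)\,b^{-1}.
\]
The group $P_G(\nu)$ contains $b$, and it contains a Borel subgroup of $G$ containing $T$. The hypothesis therefore gives
\[
\Lie P_G(\nu)+\Lie P_G(w\mu_0)=\Lie G .
\]
In other words, no weight of $T$ on $\Lie G$ is negative on both $\nu$ and $w\mu_0$. Applied to the roots of $H$, this shows that $w\mu_0$ is antidominant, so $w\mu_0=\mu_0$. Applied to $\beta$, it then shows that $\langle\beta,\nu\rangle\ge0$.

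The open cone defined by \eqref{cone} contains $-\mu_0$, so it is not empty. The rays through regular cocharacters in it are thus dense in the dual cone of $\Psi$. By duality of polyhedral cones,
\[
\beta=\sum_{\alpha\in\Psi}c_\alpha\alpha\qquad\text{with }c_\alpha\ge0 .
\]
Pairing with $\mu_0$ gives $\sum c_\alpha=1$.

The centre of $H$ acts trivially on $\Lie G$, so $\beta$ lies in the root lattice of $H$. Its component along each irreducible component of the root system therefore pairs integrally with $\mu_0$. Hence the sum of the $c_\alpha$ over each irreducible component is an integer, and only one component occurs. Now $\beta$ lies in the root lattice of that component and in the convex hull of its roots. Such an element is a weight of the adjoint representation. Since $\beta\neq0$, it is a root.
\end{proof}

\section{Proof of Theorem \ref{oneprime}}

Let $v$ be non-critical. We work over $\Qpbar$ and use the identification in Lemma \ref{transport}(b), so that $P=P_G(\mu)$. The semisimple element $\varphi_v$ lies in a maximal torus $T$ of the connected group $H$. Any Borel subgroup containing $T$ contains $\varphi_v$, and so the Main Lemma applies. Let $\mu_0$ be as there, and put $x=x(\mu_0)\in\fh$.

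Let $\fs$ be a simple factor of $\fg$ in which $x$ has a non-zero component. We shall prove that
\begin{equation}\label{contains}
\fs\subset\fh .
\end{equation}
Let $\fk$ be the projection of $\fh$ to $\fs$. Choose an admissible representation $W$ of $\fs$, for instance a tensor factor of a constituent of $V$. The element $x$ has exactly two eigenvalues on $W$, and $\fk$ is irreducible on $W$ by Proposition \ref{Faltingsplus}(a).

\medskip\noindent
\emph{Step 1. The algebra $\fk$ is simple, and its non-zero weights on $\fs$ are roots of $\fk$.}

The representation $W$ is a tensor product of faithful representations of the simple factors of $\fk$. As $x$ has only two eigenvalues on it, $x$ has a non-zero component in exactly one of these factors, say $\fk_1$.

Let $\fs=\fs^{-1}\oplus\fs^0\oplus\fs^1$ be the grading by $x$. By the Main Lemma, the weights of $T$ on $\fs^{\pm1}$ are roots of $H$. They belong to factors which act non-trivially on $\fs$, and they do not vanish on $x$. So they are roots of $\fk_1$. The Cartan subalgebras of the other factors of $\fk$ therefore centralise $\fs^{\pm1}$. But these two spaces generate an ideal of $\fs$, hence all of $\fs$. So $\fk=\fk_1$.

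Consider a non-trivial irreducible $\fk$-submodule of $\fs$. It is faithful, so one of its extreme weights does not vanish on $x$. That weight is a root. Hence all non-zero weights of the submodule are roots.

\medskip\noindent
\emph{Step 2. We have $\fk=\fs$.}

We go through the three possibilities in (E) for the pair $(\fs,W)$.

In case (ii), $\fs=\fsl(U)$. The element $x$ has trace zero on every $\fk$-summand of $U$, and this forces $U$ to be irreducible under $\fk$. By (F), $\fk=\fs$.

In case (iii), $\fs=\fso(U)$, and $x$ has just two non-zero eigenvalues on $U$, each of multiplicity one. A non-trivial irreducible $\fk$-summand must contain both eigenlines. So $U$ is the orthogonal sum of an irreducible module $U_1$ and a trivial module $U_0$. By (F), $\fk=\fso(U_1)$. The algebra $\fso(U_0)$ commutes with $\fk$, so $\dim U_0\le1$ by Schur's lemma on $W$. Suppose that $\dim U_0=1$. If $\dim U$ is odd, the spin representation $W$ is reducible under $\fk$, which is false. If $\dim U$ is even, the two half-spin representations of $\fs$ have the same restriction to $\fk$. This contradicts Proposition \ref{Faltingsplus}(b). So $U_0=0$ and $\fk=\fs$.

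In case (i), $\fs$ is $\fsl(W)$, $\fsp(W)$ or $\fso(W)$. If $\chi,\chi'$ are weights of $\fk$ on $W$ with $\chi'\ne\pm\chi$, then $\chi-\chi'$ is a weight on $\fs$. By Step 1 it is a root of $\fk$. Now apply (E) to $(\fk,W)$. The following possibilities are excluded, each by a pair of weights which are not opposite and whose difference is not a root.
\begin{itemize}
\item The representation $\wedge^k$ of $\fsl_m$, for $m\ge5$ and $2\le k\le m-2$: take two $k$-subsets with exactly $k-2$ common elements.
\item The spin representation of $\fso_{2r+1}$, for $r\ge4$: take two weights differing in three signs.
\item A half-spin representation of $\fso_{2r}$, for $r\ge5$: take two weights differing in four signs.
\end{itemize}
In view of the low rank isomorphisms and triality, it follows that $\fk$ is $\fsl(W)$, $\fsp(W)$ or $\fso(W)$, or else $\fso_7$ in its spin representation.

Suppose that $\fk\neq\fs$. If $\fs=\fsl(W)$, then $\dim W\ge3$ and $\fk$ preserves a non-degenerate bilinear form. So $W$ and its dual are isomorphic under $\fh$ but not under $\fg$, against Proposition \ref{Faltingsplus}(b). Otherwise $\fs$ preserves a form, which up to scalars is the only one preserved by $\fk$. This leaves $\fso_7\subset\fso_8$. By triality, that is the usual inclusion with $W$ a half-spin representation, and it was excluded above.

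\medskip\noindent
\emph{Step 3. Proof of \eqref{contains}.}

By Step 2, one simple factor $\fh_1$ of $\fh$ maps isomorphically onto $\fs$, and the others map to zero. The component of $x$ in $\fh_1$ is non-zero. Suppose that $\fh_1$ maps non-trivially to a second simple factor $\fs'$ of $\fg$. The image of $\fh$ in $\fs'$ is a direct sum of simple factors of $\fh$, one of which is $\fh_1$. So $x$ has a non-zero component in $\fs'$. By Step 2 for $\fs'$, the factor $\fh_1$ maps isomorphically onto $\fs'$, and the others map to zero.

Transporting $W$ through $\fs\simeq\fh_1\simeq\fs'$ gives a representation $W'$ of $\fs'$. Then $W'$ and $W$ are isomorphic under $\fh$ but not under $\fg$. This again contradicts Proposition \ref{Faltingsplus}(b). Hence $\fh_1=\fs$.

\medskip\noindent
\emph{Step 4. The ranks of $H$ and $G$ are equal.}

By (B), choose a good prime $w\nmid2p$ whose Frobenius generates a dense subgroup of a maximal torus of $H$. By (D), this Frobenius is conjugate to a semisimple element $\gamma\in G(\Qbar)$ whose class is defined over $\Q$. Let $S$ be the Zariski closure of the group generated by $\gamma$. It is a torus of dimension $\rank H$, and $\sigma S$ is conjugate to $S$ for every $\sigma\in\Gal(\Qbar/\Q)$.

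Consider the set of simple factors of $\fg$ of which $\Lie S$ contains a Cartan subalgebra. Simple factors are stable under conjugation in $G$, so this set is Galois stable. By \eqref{contains}, it includes each factor in which $[\mu_\infty]$ is non-trivial. Every Galois orbit of simple factors contains such a factor, since otherwise $\mu_\infty$ would lie in a proper subgroup defined over $\Q$. So $S$ contains a maximal torus of the derived group of $G$.

Finally, the Galois conjugates of $[\mu_\infty]$ generate the abelianisation of $G$. By Lemma \ref{transport}(a), $H$ maps onto this abelianisation, and therefore so does $S$. Thus $S$ is a maximal torus of $G$, and Lemma \ref{rank} completes the proof. \qed

\section{Proof of Theorem \ref{implication}}

Fix $\ell$, and let $V_1,\dots,V_s$ be the distinct irreducible constituents of $V\otimes\Qbar_\ell$ under $G$. By (A), they are also the distinct irreducible constituents under $G_\ell$. By (C), the weights of each $V_j$ form one Weyl orbit and have multiplicity one. Distinct constituents have distinct orbits. So for $v$ in the set of density $1$ given by (B), the Frobenius at $v$ has exactly $\sum_j\dim V_j$ distinct eigenvalues.

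The element $\varphi_v$ has the same characteristic polynomial. Hence it has distinct eigenvalues on each irreducible constituent of de Rham cohomology under $G_\dR\otimes\overline K_v$. Its centraliser in $G_\dR$ is then diagonalisable, so $\varphi_v$ is regular.

Now let $v$ be any prime at which $\varphi_v$ is regular. Only finitely many semisimple classes have a given characteristic polynomial. So $\varphi_v$ is conjugate to an element $\gamma\in G_\dR(\Qbar)$. Its connected centraliser is a maximal torus $Z$, and the Borel subgroups containing $\gamma$ are the finitely many $B_1,\dots,B_m$ which contain $Z$. For each $i$, the cosets $yZ$ for which $yB_iy^{-1}$ is transverse to $P$ form a dense open subset of $G_\dR/Z$.

Let $Y$ be the complement of the intersection of these open sets. It is defined over $\Qbar$, and
\[
\dim Y<\dim G-\rank G .
\]
If the Mumford--Tate conjecture fails for $A$, then $v$ is critical by Theorem \ref{oneprime}. So $\varphi_v$ lies in the image of $Y$ under $yZ\mapsto y\gamma y^{-1}$. Therefore $\trdeg_KK(\varphi_v)\le\dim Y$. \qed

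\section{Proof of Theorem \ref{ordinary}}

We again use Lemma \ref{transport}(b), and choose a maximal torus $T$ of $H$ containing $\varphi_v$. The $e_i$ and $f_i$ are weight vectors for $T$. Let $L^+$ and $L$ be their respective spans. The valuations of the values of characters at $\varphi_v$, suitably normalised, define a cocharacter $\nu$ of $T$ with weight $1$ on $L^+$ and $0$ on $L$. The parabolic subgroup $P_H(-\nu)$ preserves $L$.

By the Bruhat decomposition of $H$, we have $\Fil^1=bF$ with $b\in P_H(-\nu)$ and $F$ stable under $T$. Since $F$ is complementary to $L$, it equals $L^+$. The centraliser of $\nu$ preserves $L^+$, so we may take $b$ in the unipotent radical. Then $b=1+q$, where $q\in\fh$ is the map $L^+\to L$ with the matrix in \eqref{ST}.

Suppose that $q_{ii}\ne0$. The element $q$ is a sum of root vectors of $H$. So the weight of $f_i$ minus the weight of $e_i$ is a root $\alpha$. On the derived group these two weights are opposite, and therefore $\alpha/2$ is a weight of $\fh$ on $V$.

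By (A) and the hypothesis on endomorphisms, $V\otimes\Qpbar$ is irreducible under $\fh$. By (C), its weights are the Weyl conjugates of $\alpha/2$, each with multiplicity one. In particular $\fh$ is simple. A root which is divisible by $2$ in the weight lattice is a long root in a system of type $C_r$, with $r\ge1$. It has $2r$ conjugates, so $r=g$ and $\fh=\fsp_{2g}$.

The similitude character is non-trivial on $G_p$. Hence $G_p=\GSp_{2g}$, which forces $G=\GSp_{2g}$. Lemma \ref{rank} now applies. \qed

\begin{proof}[Proof of Corollary \ref{family}]
Over the residue disc of $u$, the Gauss--Manin connection identifies de Rham cohomology with the crystalline cohomology of $\mathcal A_u$ \cite{BO}. At an algebraic point, the crystalline Frobenius becomes a power of the Frobenius of $\mathcal A_u$. So one basis $e_i,f_j$ serves for all points, and the $q_{ij}$ are analytic functions on the disc.

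The complex period map has Zariski dense image in the Lagrangian Grassmannian, by the hypothesis on monodromy. The same then holds for the $p$-adic period map, as the two have the same Taylor series at an algebraic point \cite[Section 3]{LV}. So no $q_{ij}$ vanishes identically, and their product has only finitely many zeros in a closed disc.

Let $x$ be an algebraic point at which all the $q_{ij}$ are non-zero. An endomorphism of $\mathcal A_x$ over $\Qbar$ commutes with a power of Frobenius. It therefore acts diagonally, say by $a_i$ on $e_i$ and $b_j$ on $f_j$. It preserves $\Fil^1$, so $a_iq_{ij}=b_jq_{ij}$ for all $i,j$. Hence it acts as a scalar, and $\End(\mathcal A_{x,\Qbar})=\Z$. Theorem \ref{ordinary} applies to $\mathcal A_x$.
\end{proof}

\end{document}
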